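\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\GG}{\mathcal G}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Int}{Int}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\large\bf #1}\par\nopagebreak\medskip}
\newcommand{\subsect}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\smallskip}
\newcommand{\stm}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip{\sc Proof.} }
\title{Planar Algebras as a Complete Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
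We construct a II$_1$ factor whose finite index subfactors, up to conjugacy, correspond bijectively to the spherical $C^*$-planar algebras. No separable factor has this property, even for irreducible subfactors of index 16.
\end{abstract}

\sect{0. Introduction}

A subfactor usually contains more information than its planar algebra. In [J3] Jones attached to each extremal finite index inclusion $N\subset M$ of II$_1$ factors a spherical $C^*$-planar algebra $P^{N\subset M}$, built on the higher relative commutants (Theorem 4.2.1 of [J3]). Using a result of Popa ([Po2]) he showed that all spherical $C^*$-planar algebras arise in this way (Theorem 4.3.1 of [J3]). We will call them simply \emph{planar algebras}. The two theorems are not inverse to each other. As Jones observes in his introduction, passing from a subfactor to its planar algebra and back need not return the original subfactor.

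To make the question precise, fix $M$ and call two subfactors \emph{conjugate} if an automorphism of $M$ carries one onto the other. We then have a map
\[
\Pi_M:\left\{\begin{array}{c}\text{conjugacy classes of extremal}\\ \text{finite index subfactors of }M\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}\text{isomorphism classes}\\ \text{of planar algebras}\end{array}\right\},
\]
and we ask whether it can be a bijection.

Popa and Shlyakhtenko ([PS]) improved the existence theorem by showing that $\Pi_M$ is onto for $M=L(\mathbb F_\infty)$; see [GJS] for a planar approach to existence. For the hyperfinite factor $R$, each strongly amenable planar algebra has exactly one preimage ([Po1]). But $\Pi_R$ is very far from injective ([BNP],[BV]), even over Temperley-Lieb planar algebras ([BN]). At the other extreme there are factors whose finite index subfactors can all be listed ([Va],[FV],[DV],[FR]), and these realize only a small part of the planar algebras.

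The two main theorems are in \S4, and together they settle the question. The first (4.2.1) adds uniqueness to the existence theorem, with no hypothesis of amenability or on the index.

\medskip
\emph{There is a II$_1$ factor $\mathbf M$, of the cardinality of the continuum, all of whose finite index subfactors are extremal, and for which $\Pi_{\mathbf M}$ is a bijection.}
\medskip

\noindent For subfactors of $\mathbf M$, therefore, the planar algebra loses nothing. One would of course like $\mathbf M$ to have separable predual. The second theorem (4.3.1) says that this is impossible.

\medskip
\emph{If $M$ has separable predual, then either some irreducible planar algebra of index $16$ does not occur in $M$, or one of them occurs for two non-conjugate subfactors.}
\medskip

The proof of the first theorem uses the language of bimodules. In \S1 we describe an action of a tensor category by a pair of mutual commutants in a tracial von Neumann algebra. The idea comes from the Longo-Rehren inclusion and Popa's symmetric enveloping algebra ([LRe],[Ma],[Po4]; see also [JP]), and it lets us manipulate actions by ordinary amalgamated free products. In \S2 we imitate the group theory of [HNN] to obtain a category $\U$ in which each countable category sits in just one way, up to inner conjugation. In \S3 we build a factor whose finite index bimodules are exactly the objects of $\U$. The realization theorems of [FV] and [FR] do not cover $\U$. Instead we eliminate the unwanted bimodules one at a time, as Dushnik and Miller ([DM]) did for symmetries of ordered sets, using maximal abelian subalgebras constructed by Popa's method ([Po7]).

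The second theorem is proved with the group-type subfactors of Bisch and Haagerup ([BH]). Bijectivity would give certain finitely generated groups of automorphisms so many extensions that they would have to be discrete. In the separable case we can use the same extensions, and a limit, to produce such a group that is not discrete.

We use no axioms beyond ZFC. Under the continuum hypothesis the two theorems show that the smallest possible dimension of $L^2(\mathbf M)$ is that of the continuum; without it we have not decided whether a smaller uncountable dimension can occur. Nor do we answer Jones' question of which planar algebras come from subfactors of $R$. For recent progress on it see [Ki] and [WW].

\sect{1. The Formalism}

Our von Neumann algebras carry a faithful normal tracial state $\tau$ and need not be separable. The \emph{density} of $M$ is the Hilbert dimension of $L^2(M)$, and $\cc=2^{\aleph_0}$. We put $M^n=M_n(\mathbb C)\otimes M$, and for a left $M$-module $E$ and a projection $p\in M^n$ we write $pE^n$ for $p(\mathbb C^n\otimes E)$.

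For a II$_1$ factor $M$, $\Bim(M)$ is the tensor category of finite index $M$-$M$ bimodules. The space $E^0$ of bounded vectors of such a bimodule has inner products ${}_M\la\ ,\ \ra$ and $\la\ ,\ \ra_M$. It has a finite right basis $(\xi_i)$ and a finite left basis $(\zeta_j)$:
\[
\eta=\sum_i\xi_i\la\xi_i,\eta\ra_M=\sum_j{}_M\la\eta,\zeta_j\ra\zeta_j\qquad(\eta\in E^0).
\]
The vectors $\sum\xi_i\otimes\bar\xi_i$ and $\sum\bar\zeta_j\otimes\zeta_j$ are central and solve the conjugate equations. Call $E$ \emph{balanced} if each irreducible summand has equal left and right dimensions. This solution is then standard in the sense of [LR].

\stm{Definition 1.1.} A \emph{category} will be a small rigid $C^*$-tensor category with simple unit, subobjects and direct sums. Subcategories are full, and an \emph{embedding} is a fully faithful unitary tensor functor. We write $|\C|$ for the number of isomorphism classes of simple objects, and call $\C$ \emph{countable} if $|\C|\le\aleph_0$.

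\medskip
For each object $X$ fix a conjugate $\bar X$ and a standard evaluation $\e_X:X\otimes\bar X\to1$, so that $\e_X\e_X^*=d(X)$.

\stm{Definition 1.2.} An \emph{action} of $\C$ on a II$_1$ factor $M$ is an embedding $G:\C\to\Bim(M)$ with balanced values. For $s\in G(X)^0$ and $t\in G(Y)^0$ we write $st$ for the image of $s\otimes t$ in $G(X\otimes Y)$. Uniqueness of standard solutions identifies $G(\bar X)$ with $\overline{G(X)}$, in such a way that $G(\e_X)(s\bar t)={}_M\la s,t\ra$ for $s,t\in G(X)^0$.

A \emph{morphism} from $G$ to an action $G'$ on $M'$ is a natural family of isometries $G(X)\to G'(X)$ preserving $1$, bounded vectors, products and bars. It is a \emph{conjugacy} if the isometries are onto.

\medskip
Thus two actions $G,G'$ on the same factor are conjugate if and only if the tensor functors $G'$ and $T\otimes G\otimes\bar T$ are unitarily isomorphic, for the bimodule $T$ of some automorphism.

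\stm{Proposition 1.3} Every category has an action.

\pf By [GY1] and [GY2, Theorem 1.1] every category, of any cardinality, has an embedding $G$ in $\Bim(M)$ for some II$_1$ factor $M$. For simple $X$ let $\chi(X)$ be the ratio of the left and right dimensions of $G(X)$. Both the standard solutions and those given by bases are closed under tensor product, so $\chi(Z)=\chi(X)\chi(Y)$ for simple $Z\subset X\otimes Y$. A trace scaling flow on $R\otimes B(\ell^2)$ gives a one-parameter group of invertible $R$-$R$ bimodules $T_\lambda$, with ratio $\lambda>0$. Then $X\mapsto G(X)\otimes T_{1/\chi(X)}$ is an action on $M\otimes R$. \qed

\medskip
Let $\C^{\rm op}$ be $\C$ with its arrows reversed and the same tensor product. We fix an action $F$ of $\C^{\rm op}$ on a factor $N$ and regard $F$ as a contravariant functor on $\C$. Then $F(\e_X)1=\sum\xi_i\bar\xi_i$ for a right basis $(\xi_i)$ of $F(X)$.

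\stm{Definition 1.4.} An \emph{extension} is a tracial von Neumann algebra $S\supset N$ such that the $N$-$N$ bimodule $L^2(S)$ is a direct sum of bimodules $F(X)$ with $X$ simple. The number of summands is the \emph{size} of $S$, and the $X$'s that occur form its \emph{support}. Put $M=N'\cap S$ and
\[
G_S(X)=\Hom_{N\text{-}N}(F(X),L^2(S)),\qquad \|s\|^2=\sum_i\|s(\xi_i)\|_2^2 .
\]
Then $G_S$ is a $*$-functor to $M$-$M$ bimodules. We call $S$ \emph{reflexive} if $M$ is infinite dimensional and $M'\cap S=N$.

\medskip
Let $G_S(X)^0$ consist of those $s$ with $s(F(X)^0)\subset S$. For any $s$ the element $h=\sum s(\xi_i)s(\xi_i)^*$ of $L^1(S)$ commutes with $N$, so it lies in $L^1(M)$, and $\|ms\|^2=\tau(m^*mh)$ for $m\in M$. Hence $G_S(X)^0$ is the space of left bounded vectors. Multiplying $s$ by spectral projections of $h$ shows that it is dense. For such vectors put
\[
(st)(\xi\eta)=s(\xi)t(\eta),\qquad \bar s(\bar\xi)=s(\xi)^* .
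\]
These formulae show that the elements $s(\xi)$ span a weakly dense $*$-subalgebra of $S$. They also show that, for infinite $\kappa$, a tracial algebra generated by at most $\kappa$ extensions of size at most $\kappa$ is again an extension of size at most $\kappa$.

\stm{Proposition 1.5} If $S$ is reflexive then $M$ is a II$_1$ factor, the support of $S$ is the set of simple objects of a subcategory $\D$, and $G_S$ is an action of $\D$ on $M$. An inclusion $S\subset\tilde S$ of reflexive extensions gives a morphism $G_S\to G_{\tilde S}|_\D$.

\pf Write $G=G_S$. The centre of $M$ lies in $N\cap N'$, so $M$ is a II$_1$ factor. The left inner product is
\[
{}_M\la s,t\ra=\sum_i s(\xi_i)t(\xi_i)^*=G(\e_X)(s\bar t).
\]
Since products of right bases are right bases, $s\otimes t\mapsto st$ is an isometry $G(X)\otimes_MG(Y)\to G(X\otimes Y)$, natural and associative. The map $s\mapsto\bar s$ is antiunitary because the left and right traces of $s^*s\in\End F(X)$ agree.

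We claim that the isometry is onto when $X$ is in the support and $Y$ is arbitrary. Take $0\ne s\in G(X)^0$. As $F(X)$ is irreducible we may normalize $s$ so that $E_N(s(\xi)s(\eta)^*)={}_N\la\xi,\eta\ra$. On any finite set, $E_N=E_{M'\cap S}$ is approximated in $\|\ \|_2$ by convex combinations $\sum\lambda_k\operatorname{Ad}u_k$ with $u_k$ unitary in $M$. So we can make
\[
\sum_k s_k(\xi_i)s_k(\zeta_j)^*,\qquad s_k=\lambda_k^{1/2}u_ks,
\]
as close as we like to ${}_N\la\xi_i,\zeta_j\ra$ for all $i,j$. Given $r\in G(X\otimes Y)^0$, put $t_k(\eta)=\sum_js_k(\zeta_j)^*r(\zeta_j\eta)$. Centrality of $\sum\bar\zeta_j\otimes\zeta_j$ gives $t_k\in G(Y)^0$. For $\eta$ in a right basis of $F(Y)$, $\sum_ks_k(\xi_i)t_k(\eta)$ is close to $\sum_j{}_N\la\xi_i,\zeta_j\ra r(\zeta_j\eta)=r(\xi_i\eta)$. This proves the claim.

The support is closed under conjugates. If it contains $X$ and $Y$, and $Z\subset X\otimes Y$ is simple, then $Y\subset\bar X\otimes Z$. So $0\neq G(Y)\subset G(\bar X)\otimes_MG(Z)$ and $Z$ is in the support. Thus $\D$ is a subcategory and $G$ is a unitary tensor functor on it.

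For any bimodule $E$, the map $E\otimes_M\bar E\to L^2(M)$ given by the left inner product has squared norm equal to the right dimension of $E$. For $G(X)$ this map is $G(\e_X)$, so the right dimension is $d(X)$. Using $\bar X$, so is the left dimension. The central vectors of $G(Z)$ are the maps with range in $L^2(M'\cap S)=F(1)$, so they form the space $\Hom_\C(1,Z)$. By Frobenius reciprocity $G$ is fully faithful. The last assertion is clear. \qed

\stm{Proposition 1.6} Every action $G$ of a subcategory $\D\subset\C$ is of the form $G_S$ for a reflexive extension $S=S(G)$. Morphisms of actions, and restrictions to smaller subcategories, are induced by inclusions of these extensions over $N$.

\pf Let $G$ act on $M$. Let $\mathcal S$ be the quotient of the algebraic sum $\bigoplus_{X\in\D}F(X)^0\otimes G(X)^0$ by the relations $F(f)\xi\otimes s=\xi\otimes G(f)s$, for arrows $f$ of $\D$. It is isomorphic to the same sum taken over representatives of the simple objects. Put
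\[
(\xi\otimes s)(\eta\otimes t)=\xi\eta\otimes st,\qquad(\xi\otimes s)^*=\bar\xi\otimes\bar s .
\]
This is a $*$-algebra, since standard solutions are unique up to a unitary and are compatible with sums, tensor products and conjugates. Let $\tau$ be $\tau\otimes\tau$ on the summand $N\otimes M$ and zero on the other simple summands. Distinct summands are orthogonal for $\tau(xy^*)$, and on the summand of $X$
\[
\tau\big((\xi\otimes s)(\eta\otimes t)^*\big)=d(X)^{-1}\,\tau({}_N\la\xi,\eta\ra)\,\tau({}_M\la s,t\ra).
\]
So $\tau$ is positive definite, and it is a trace because the bars are antiunitary. For right bases $(\xi_i)$ and $(s_k)$,
\[
\sum_{i,k}(\xi_i\otimes s_k)(\xi_i\otimes s_k)^*=F(\e_X)1\otimes G(\e_X^*)1=d(X).
\]
The $\xi_i\otimes s_k$ and the unitaries of $N$ and $M$ generate $\mathcal S$, so $\mathcal S$ acts by bounded operators in the GNS representation. Let $S$ be its weak closure. Up to normalization $L^2(S)=\bigoplus_{X\text{ simple}}F(X)\otimes G(X)$. As $F$ and $G$ are full, $N'\cap S=M$ and $M'\cap S=N$, and $s\mapsto(\xi\mapsto\xi\otimes s)$ identifies $G$ with $G_S$. Morphisms and restrictions give trace preserving $*$-homomorphisms between the algebras $\mathcal S$, and these extend to the weak closures. \qed

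\stm{Definition 1.7.} If $E$ is an $A$-$B$ bimodule, write $A\prec_EB$ if $E$ has a non-zero sub-bimodule of finite dimension over $B$. Otherwise $E$ is called \emph{weakly mixing}. When $E=L^2(L)$ for an algebra $L$ containing $A$ and $B$ we write $A\prec_LB$.

\medskip
By Popa's criterion ([Po6, \S2]), $E$ is weakly mixing if and only if there is a net of unitaries $u\in A$ with $\|\la\xi,u\eta\ra_B\|_2\to0$ for all right bounded $\xi,\eta$, or just for a dense set of them. (Both conditions say that $E\otimes_B\bar E$ has no non-zero $A$-central vector.) So weak mixing passes to direct sums, and to $E\otimes_BK$ for any $B$-$B_1$ bimodule $K$. In particular it survives when $B$ is replaced by a subalgebra. The next lemma is a form of [IPP, Theorem 1.1].

\stm{Lemma 1.8} Let $\tilde S=S*_BL$ and $Q\subset pS^np$. If $pL^2(S)^n$ is weakly mixing as a $Q$-$B$ bimodule, then $p(L^2(\tilde S)\ominus L^2(S))^n$ is weakly mixing as a $Q$-$S$ bimodule, and $Q'\cap p\tilde S^np\subset pS^np$.

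\pf Splitting off the first letter of a reduced word gives $L^2(\tilde S)\ominus L^2(S)\cong L^2(S)\otimes_BK$ for a $B$-$S$ bimodule $K$, whence the first assertion. If $x$ commutes with $Q$, the columns of $x-E_{S^n}(x)$ generate a $Q$-$S$ sub-bimodule of finite dimension, so they vanish. \qed

\sect{2. A Homogeneous Category}

\noindent{\bf Lemma 2.1} Let $\varphi:\D\to\C$ be an embedding, $G$ an action of $\C$ and $H$ an action of $\D$. There are an action $G'$ of $\C$ and morphisms $i:G\to G'$ and $j:H\to G'\varphi$. Given also an action $K$ of $\D$ and morphisms $a:K\to G\varphi$ and $b:K\to H$, one can arrange that $ia=jb$.

\pf Identify $\D$ with its image and put
\[
S=\big(S(G)*_{S(K)}S(H)\big)*_N(N\otimes R),
\]
with $N$ in place of $S(K)$ if $K$ is not given. This is an extension. As $R$ is diffuse, $L^2(N\otimes R)$ is a weakly mixing $R$-$N$ bimodule, so $R'\cap S=N$ by 1.8. Thus $S$ is reflexive and we may take $G'=G_S$. \qed

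\stm{Proposition 2.2} For any two embeddings $\varphi_0,\varphi_1:\D\to\C$ there is an action $G$ of $\C$ such that $G\varphi_0$ and $G\varphi_1$ are conjugate.

\pf Let $\varphi_n$ be $\varphi_0$ or $\varphi_1$ according to the parity of $n$. We construct actions $G_n$ of $\C$ and morphisms
\[
i_n:G_n\to G_{n+1},\qquad j_n:G_n\varphi_n\to G_{n+1}\varphi_{n+1},\qquad j_{n+1}j_n=i_{n+1}i_n .
\]
Take any $G_0$, and get $G_1,i_0,j_0$ from 2.1 with $\varphi=\varphi_1$ and $H=G_0\varphi_0$. To continue, apply 2.1 with $G=G_{n+1}$, $\varphi=\varphi_n$, $H=G_{n+1}\varphi_{n+1}$, $K=G_n\varphi_n$, $a=i_n$ and $b=j_n$.

Regard the $i_n$ as inclusions and let $S$ be the tracial completion of $\bigcup S(G_n)$. If $x\in S$ commutes with $N'\cap S$, its expectation on each $S(G_n)$ lies in $N$. So $S$ is reflexive. For $G=G_S$, the space $G(X)$ is the closure of $\bigcup G_n(X)$. The relations show that $j_{n+2}$ extends $j_n$, and that the limits of the even and of the odd $j_n$ are inverse to each other. They give the conjugacy. \qed

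\medskip
We will twice use the following remark. Suppose that in a construction of length $\cc$ at most $\cc$ tasks become available at each stage. Since $\cc$ can be split into $\cc\times\cc$ cofinal subsets, we can schedule the tasks so that each is performed at some later stage. Recall too that every countable subset of $\cc$ is bounded.

\stm{Theorem 2.3} There is a category $\U$ with $|\U|\le\cc$ in which every countable category embeds, and such that any two embeddings $\varphi_0,\varphi_1$ of a countable category satisfy $\varphi_1\cong T\otimes\varphi_0\otimes\bar T$ for some invertible object $T$.

\pf We build an increasing chain $(\C_\alpha)_{\alpha<\cc}$ with $|\C_\alpha|\le\cc$, taking unions at limits. A countable category is specified by countably many complex numbers, so there are at most $\cc$ of them up to equivalence. Likewise each has at most $\cc$ embeddings in $\C_\alpha$ up to isomorphism.

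There are two kinds of task. For a countable category $\D$ we let $\C_{\alpha+1}$ be the Deligne product $\C_\alpha\boxtimes\D$. For a pair of embeddings of a countable category in $\C_\alpha$ we take an action as in 2.2, and let $\C_{\alpha+1}$ be generated by its range and the bimodule of the conjugating automorphism. In both cases we replace $\C_{\alpha+1}$ by an equivalent category containing $\C_\alpha$. Put $\U=\bigcup\C_\alpha$. Up to isomorphism, every embedding of a countable category in $\U$ takes values in some $\C_\alpha$. \qed

\sect{3. Eliminating Bimodules}

We want an action of $\U$ that accounts for every finite index bimodule. An unwanted bimodule is given by a homomorphism $\psi:M\to pM^np$. We will find an abelian subalgebra $A$, put a copy of $R$ in its commutant, and see to it that the commutant of $\psi(A)$ stays too small to contain $\psi(R)$. As usual ``masa'' means maximal abelian $*$-subalgebra.

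\subsect{3.1. Generic masas}

The next lemma is a Baire category version of the construction in [Po7].

\stm{Lemma 3.1.1} Let $B$ be a separable II$_1$ factor and let $E,\tilde E$ be separable $B$-$B$ bimodules, $E$ having no non-zero central vector. There are $\cc$ masas $A_s\subset B$ with $A_s\not\prec_EA_s$ for all $s$, and $A_s\not\prec_{\tilde E}A_t$ for $s\ne t$.

\pf By a partition we mean a finite dimensional abelian subalgebra $D\subset B$. Put $\Delta_D\xi=\sum f\xi f$, summed over its minimal projections. We need three facts about a given $D$.

\smallskip
(a) \emph{For finitely many $y\in B$ there is $D_1\supset D$ with all $\|\Delta_{D_1}y-E_D(y)\|_2$ arbitrarily small.} By [Po3] the ultrapower of each corner $fBf$ contains a diffuse abelian algebra free from $fBf$. Lift a partition of it into many projections of equal trace.

(b) \emph{For finitely many $\xi\in E$ there is $D_1\supset D$ with all $\|\Delta_{D_1}\xi\|$ arbitrarily small.} By taking direct sums it suffices to treat one vector, and we may assume $\xi=\Delta_D\xi\neq0$. Since $B$ is a factor, $fEf$ has no non-zero $fBf$-central vector. So $0$ is in the closed convex hull of the $u\xi u^*$, with $u$ unitary in $D'\cap B$. Hence $\|u\xi u^*-\xi\|>\|\xi\|$ for some such $u$ with finite spectrum. For $D_1=D\vee\{u\}$ we get $2\|\xi-\Delta_{D_1}\xi\|>\|\xi\|$, so $\|\Delta_{D_1}\xi\|^2\le\frac34\|\xi\|^2$. Now iterate.

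(c) \emph{There are self-adjoint unitaries $u_n\in D'\cap B$ with $u_n\to0$ weakly and $u_n\xi u_n\to0$ weakly for all $\xi\in E$.} Take $D_1$ as in (b), with minimal projections $f$ of small trace, and put $u=\sum\pm f$ with independent random signs. In any bimodule the mean values of $|\la\eta,u\xi\ra|^2$ and $|\la\eta,u\xi u-\Delta_{D_1}\xi\ra|^2$ are at most $2\|\eta\|^2\max_f\|f\xi\|^2$. This gives (c) by separability.

\smallskip
Let $\mathcal X$ be the space of sequences $(r_k)$ of commuting self-adjoint unitaries in $B$ with $\tau(r_{k_1}\cdots r_{k_m})=0$ for $k_1<\dots<k_m$. With the product $\|\ \|_2$ topology it is a Polish space without isolated points. A point gives partitions $D_k=\{r_1,\dots,r_k\}''$ and an abelian algebra $A=\bigvee D_k$. For $\e>0$ consider the following open conditions.
\begin{itemize}
\item[(1)] Given $y\in B$: for some $k$, $\|\Delta_{D_k}y-E_{D_k}(y)\|_2<\e$.
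\item[(2)] Given finitely many right bounded $\xi,\eta\in E$: for some $k$ and some unitary $u\in D_k$, all $\|\Delta_{D_k}\la\xi,u\eta\ra_B\|_2<\e$.
\item[(3)] Given finitely many right bounded $\xi,\eta\in\tilde E$, for a pair of points with partitions $D_k,\tilde D_k$: for some $k$ and some unitary $u\in D_k$, all $\|\Delta_{\tilde D_k}\la\xi,u\eta\ra_B\|_2<\e$.
\end{itemize}
The inequalities persist under refinement. Any refinement of $D_k$ can be perturbed slightly to have dyadic traces, and it then lies in some $D_l$ for a point with the same $r_1,\dots,r_k$. So to prove that a condition is dense it is enough to meet it by refining a given partition $D$.

For (1) use (a). For (2) take $u_n$ from (c). For minimal $f\in D$ the projections $f(1\pm u_n)/2$ have traces tending to $\tau(f)/2$, while $\tau(\la\xi,u_n\eta\ra_Bf(1\pm u_n))\to0$. So the expectation of $\la\xi,u_n\eta\ra_B$ on $D\vee\{u_n\}$ tends to $0$. Fix a large $n$ and apply (a). For (3) take $u=r_l$ from the first sequence, with $l$ so large that $\la\xi,u\eta\ra_B$ has small expectation on the given partition of the second. Refine the latter by (a).

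Impose these conditions for rational $\e$ and countable dense sets of $y,\xi,\eta$. Condition (1) makes $A$ a masa. Since $\|E_A(y)\|_2\le\|\Delta_{D_k}y\|_2$, conditions (2) and (3) give the required weak mixing. By Mycielski's theorem ([Ke, 19.1]) there is a Cantor set whose points satisfy (1) and (2) and whose pairs of distinct points satisfy (3). \qed

\subsect{3.2. A counting lemma}

\noindent{\bf Definition 3.2.1.} An abelian subalgebra $A$ of a II$_1$ factor $L$ is \emph{nearly maximal} if there is $c>0$ with $E_A(x)\ge cx$ for all positive $x\in A'\cap L$.

\medskip
By the Pimsner-Popa inequality ([PP]), $A$ is then nearly maximal in any factor containing $L$ with finite index. Also, any masa $\tilde A\supset A$ is a finitely generated $A$-module. Indeed, for a projection $e\in\tilde A$ the function $E_A(e)$ is at least $c$ on its support. If $\tilde Ae\ne Ae$, there is a non-zero projection $e'\le e$ with $E_A(e')\le\frac12E_A(e)$, and this cannot be repeated indefinitely. So below any projection we find, by exhaustion, a projection $e$ with the same $A$-support and with $\tilde Ae=Ae$. Removing such projections from $1$ in turn, we finish in at most $1/c$ steps.

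\stm{Lemma 3.2.2} Let $E$ be a finite index $L_1$-$L_2$ bimodule, where $L_1,L_2$ are II$_1$ factors of density at most $\kappa$, and let $A\subset L_2$ be abelian. Let $(A_s)$ be nearly maximal abelian subalgebras of $L_1$, lying in a subalgebra $B$ with $A_s\not\prec_BA_t$ for $s\ne t$. Then
\begin{itemize}
\item[(i)] $A_s\prec_EA$ for at most $\kappa$ values of $s$;
\item[(ii)] if $A$ is nearly maximal, $A\prec_{\bar E}A_s$ for at most $\kappa$ values of $s$.
\end{itemize}

\pf Let $L$ be the commutant of the right action of $L_2$ on $E\oplus L^2(L_2)$, and let $e_1,e_2$ be the projections on the summands. Then $L$ is a II$_1$ factor of density at most $\kappa$, $L_1\subset e_1Le_1$ has finite index, $L_2=e_2Le_2$ and $E=e_1L^2(L)e_2$. Choose masas $\tilde A_s\supset A_s$ and $\tilde A\supset A$ of the two corners. By finite generation, the relation in (i) gives $\tilde A_s\prec_E\tilde A$ and the one in (ii) gives $\tilde A\prec_{\bar E}\tilde A_s$.

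By [Po5, Theorem A.1], two masas related by $\prec$ have unitarily conjugate corners. (To have masas of one factor, first cut by suitable projections of equal trace.) So in either case there is a partial isometry $v_s\ne0$ with
\[
v_s^*v_s\in\tilde A,\qquad v_sv_s^*\in\tilde A_s,\qquad v_s\tilde Av_s^*=\tilde A_sv_sv_s^* .
\]
For two such indices $s\ne t$, the element $w=v_sv_t^*$ satisfies $A_sw\subset w\tilde A_t$. So the closure of $E_B(w\tilde A_t)$ is an $A_s$-$A_t$ sub-bimodule of $L^2(B)$, finitely generated over $A_t$. It must be zero, so $\tau(w)=0$. The $v_s$ are therefore orthogonal in $L^2(L)$. \qed

\subsect{3.3. Towers of extensions}

Fix $\C$, $F$ and $N$ as in \S1. A \emph{tower} is a well ordered chain of extensions with
\[
S_0=N\otimes R,\qquad S_{\beta+1}=S_\beta*_{N\otimes A_\beta}L_\beta,
\]
and with completed unions at limits. Here $A_\beta\subset N'\cap S_\beta$ is separable and abelian, and $L_\beta\supset N\otimes A_\beta$ is an extension of countable size.

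For a set $J$ of indices let $S_J$ be generated by $S_0$ and the $L_\beta$ with $\beta\in J$. An ordinal is the set of its predecessors, so the notations agree. The extension $S_J$ has size at most $|J|+\aleph_0$. Put $M_J=N'\cap S_J$ and $G_J=G_{S_J}$. Call $J$ \emph{closed} if $A_\beta\subset S_{J\cap\beta}$ for all $\beta\in J$. Ordinals are closed, as are unions of closed sets. Every countable subset of $S_\alpha$ lies in $S_I$ for a countable closed $I\subset\alpha$.

\stm{Definition 3.3.1.} Let $Q\subset pM_J^np$ and let $A\subset M_J$ be abelian. We say that $Q$ \emph{avoids $A$ in $S_J$} if $pL^2(S_J)^n$ is weakly mixing as a $Q$-$(N\otimes A)$ bimodule.

\medskip
Since $L^2(S_J)=\bigoplus F(X)\otimes G_J(X)$, a sufficient condition is
\[
Q\not\prec_{pG_J(X)^n}A\quad\text{for all $X$ in the support of $S_J$.}\tag{3.3.2}
\]
The second part of the next lemma says that the steps in a closed set may be carried out first. It is an analogue of Hill's lemma for abelian groups ([Hi]).

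\stm{Lemma 3.3.3} (i) Every $S_J$ is reflexive.

(ii) If $I$ is closed and $\beta\notin I$, then $S_{I\cup(\beta+1)}=S_{I\cup\beta}*_{N\otimes A_\beta}L_\beta$.

\pf (i) The algebra $R\subset S_0$ does not embed in a finite type I algebra, so it satisfies (3.3.2) for every abelian $A$. By 1.8 and induction $R'\cap S_\beta=N$ for all $\beta$, and $R\subset M_J$.

(ii) Put $J=I\cup\beta$ and $B_\gamma=N\otimes A_\gamma$. We show by induction on $\gamma\ge\beta$ that $L_\beta$ and $S_{J\cap\gamma}$ are free over $B_\beta$. This holds for $\gamma=\beta$ and passes to limits. It remains to treat the step from $\gamma$ to $\gamma+1$ when $\gamma\in J$ and $\gamma>\beta$. As $J$ is closed, $T=S_{J\cap\gamma}$ contains $B_\beta$ and $B_\gamma$. Also $L_\gamma$ is free over $B_\gamma$ from $S_\gamma$, which contains $L_\beta$ and $T$. So these three algebras generate
\[
(L_\beta*_{B_\beta}T)*_{B_\gamma}L_\gamma=L_\beta*_{B_\beta}(T*_{B_\gamma}L_\gamma),
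\]
as required. \qed

\subsect{3.4. The construction}

\noindent{\bf Theorem 3.4.1} A category $\C$ with $|\C|\le\cc$ has an action $G$ on a II$_1$ factor $M$ of density at most $\cc$ such that $G:\C\to\Bim(M)$ is an equivalence.

\pf We build a tower of length $\cc$, with two kinds of task.
\begin{itemize}
\item[(a)] A simple object $X$ of $\C$.
\item[(b)] A countable closed set $I$ of earlier stages, and a unital normal homomorphism $\psi:M_I\to pM_I^np$ whose range has finite index. We require that for $X$ in the support of $S_I$ the $M_I$-$M_I$ bimodule $pG_I(X)^n$, with left action through $\psi$, has no non-zero central vector.
\end{itemize}
At most $\cc$ tasks are available at each stage, and we schedule them as in \S2, filling any unused stages with tasks of kind (a). At each stage $\beta$ of kind (b) we will choose a diffuse nearly maximal abelian subalgebra $Q_\beta\subset p_\beta M_\beta^{n_\beta}p_\beta$. We maintain the condition
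\[
Q_\beta\text{ avoids }A_\gamma\text{ in }S_\gamma\quad\text{for all }\gamma\ge\beta.\tag{3.4.2}
\]
By 1.8 the relative commutant of $Q_\beta$ then never grows, so $Q_\beta$ remains nearly maximal.

Suppose we have reached stage $\alpha$, and put $\kappa=|\alpha|+\aleph_0<\cc$. For a task (a) take $A_\alpha=\mathbb C$, and let $L_\alpha$ be the commutant of the right action of $N$ on $L^2(N)\oplus F(X)$. This is an extension of finite size with $X$ in its support. Condition (3.4.2) holds because the $Q_\beta$ are diffuse.

For a task (b) apply 3.1.1 to
\[
B=M_I,\qquad E=\bigoplus_XpG_I(X)^n,\qquad \tilde E=L^2(B)\oplus L^2(pB^np),
\]
where $X$ runs over the support of $S_I$ and $B$ acts on both sides of $L^2(pB^np)$ through $\psi$. Write $A(s)$ for the resulting masas. The algebras $\psi(A(s))$ are nearly maximal in $pB^np$, and no two of them are related by $\prec$ there. We discard two sets of indices.

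First let $Q(s)$ stand for either $\psi(A(s))$ or $A(s)$, reading $p=n=1$ in the second case. Discard $s$ if, for some $\beta\in\alpha\setminus I$, $Q(s)$ does not avoid $A_\beta$ in $S_{I\cup\beta}$. Take the least such $\beta$. By 3.3.3(ii) and 1.8, $Q(s)$ has the same relative commutant in $pS_{I\cup\beta}^np$ as in $pS_I^np$, so it is nearly maximal in $pM_{I\cup\beta}^np$. By (3.3.2),
\[
Q(s)\prec_{pG_{I\cup\beta}(X)^n}A_\beta
\]
for some $X$ in the support of $S_{I\cup\beta}$. There are at most $\kappa$ pairs $(\beta,X)$, and by 3.2.2(i) each accounts for at most $\kappa$ indices. So at most $\kappa$ indices are discarded. For the others, $A(s)$ is a masa of $M_\alpha$, by 3.3.3(ii) and 1.8 again.

Among these, discard $s$ if some earlier $Q_\beta$ does not avoid $A(s)$ in $S_\alpha$. By (3.3.2) and 3.2.2(ii) we again lose at most $\kappa$ indices. Choose one of the remaining ones and put
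\[
A_\alpha=A(s),\qquad L_\alpha=N\otimes A_\alpha\otimes R,\qquad Q_\alpha=\psi(A_\alpha).
\]
By the first selection $Q_\alpha$ is nearly maximal in $pM_\alpha^np$. For (3.4.2) it remains to see that $Q_\alpha$ avoids $A_\alpha$ in $S_\alpha$. Write
\[
pL^2(S_\alpha)^n=pL^2(S_I)^n\oplus\bigoplus_{\beta\in\alpha\setminus I}p\big(L^2(S_{I\cup(\beta+1)})\ominus L^2(S_{I\cup\beta})\big)^n .
\]
The first summand is a weakly mixing $Q_\alpha$-$(N\otimes A_\alpha)$ bimodule because $A(s)\not\prec_EA(s)$. By 1.8 the summand indexed by $\beta$ is weakly mixing even over $S_{I\cup\beta}$, which contains $N\otimes A_\alpha$. This completes the construction.

Put $M=M_\cc$ and $G=G_\cc$. By 1.5 and the tasks (a), $G$ is an action of all of $\C$. Suppose that some irreducible finite index bimodule $H$ is not in its range. Write $H=pL^2(M)^n$, with left action through a finite index embedding $\psi:M\to pM^np$. By Frobenius reciprocity, $H\otimes_MG(X)=pG(X)^n$ has no non-zero central vector for any $X$. We claim that there is a countable closed $I$ such that
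\begin{itemize}
\item[(1)] $p\in M_I^n$, \ $\psi(M_I)\subset M_I^n$ and $E_{\psi(M)}(pM_I^np)\subset\psi(M_I)$;
\item[(2)] for $X$ in the support of $S_I$ and $\xi$ in a dense subset of $pG_I(X)^n$, zero is in the closed convex hull of the $\psi(u)\xi u^*$ with $u$ unitary in $M_I$.
\end{itemize}
Indeed, start with a countable closed $I_0$ such that $p\in M_{I_0}^n$. Since $S_{I_k}$ has countable size, all the elements that (1) and (2) call for at $I_k$ can be found in some countable closed $I_{k+1}\supset I_k$. Take $I=\bigcup I_k$.

By (1) and the Pimsner-Popa inequality, $\psi(M_I)\subset pM_I^np$ has finite index. With (2) this shows that $(I,\psi|_{M_I})$ is a task, performed at some stage $\alpha$. The copy of $R$ in $L_\alpha$ lies in $A_\alpha'\cap M$, so $\psi(R)$ commutes with $Q_\alpha$. On the factor $\psi(R)$ the expectation $E_{Q_\alpha}$ is therefore the scalar trace. But $Q_\alpha$ is nearly maximal in $pM^np$, so the traces of the non-zero projections of $R$ are bounded below, which is absurd. \qed

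\sect{4. Planar algebras and subfactors}

\noindent{\bf 4.1 \ Background on subfactors}

\smallskip
We record the known results that will be used.

\medskip\noindent{\bf 4.1.1} \ For $N\subset M$ of finite index, the $M$-$M$ bimodule $Q=L^2(\la M,e_N\ra)$ with its multiplication is a Q-system. It generates a countable subcategory $\D\subset\Bim(M)$, which is balanced if and only if $N\subset M$ is extremal. Two extremal subfactors have isomorphic planar algebras if and only if their pairs $(\D,Q)$ are equivalent. If $G$ is an action of $\D$ on $\tilde M$, the bounded vectors of $G(Q)$ form a II$_1$ factor containing $\tilde M$, whose Q-system is $G(Q)$. See [Ma],[Mu],[Gh].

\medskip\noindent{\bf 4.1.2} \ Every finite index inclusion of II$_1$ factors $M\subset\tilde M$ is the basic construction for a subfactor $N\subset M$ ([J1, Lemma 3.1.8]). This $N$ is unique up to conjugation by a unitary of $M$ ([PP, Corollary 1.8]).

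\medskip\noindent{\bf 4.1.3} \ Call $(\Gamma,\omega,h,k)$ a \emph{marked group} if $\Gamma$ is generated by elements $h,k$ of order 4, $k^2$ does not normalize $\la h\ra$, and $\omega\in H^3(\Gamma,\mathbb T)$ is trivial on $\la h\ra$ and on $\la k\ra$. A \emph{realization} on a II$_1$ factor $L$ is an embedding $\Gamma\subset\Out L$ with obstruction $\omega$. One exists on some factor, by 1.3 for the category ${\rm Vec}_\Gamma^\omega$. Lifting $h$ and $k$ to actions of $\Z_4$ gives the subfactor
\[
N=L^{\la k\ra}\subset L\rtimes\la h\ra=M
\]
of [BH]. It has index 16, and it is irreducible since $\la h\ra\cap\la k\ra=1$.

The inclusions $L\subset M$ and $L\subset\la L,e_N\ra$ are given by the Q-systems in ${\rm Vec}_\Gamma^\omega$ supported on $\la h\ra$ and $\la k\ra$. These are unique because $H^2(\Z_4,\mathbb T)=0$. So the planar algebra of $N\subset M$ depends only on the marked group. Conversely, any subfactor with this planar algebra comes from a realization of the same marked group. For the planar algebra detects the intermediate subfactor ([Bi]), and with it the category of $L$-$L$ bimodules and these two Q-systems ([Mu]).

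\medskip\noindent{\bf 4.1.4} \ A separable II$_1$ factor $L$ is \emph{McDuff} if $L\cong L\otimes R$. This property passes in both directions along finite index inclusions ([PP, Proposition 1.11]). If $L$ is not McDuff, then $\overline{\Int L}/\Int L$ is abelian ([Co, Theorem 2.2.1]). The group $\GG(L)=\Aut L/\overline{\Int L}$ is Polish.

\subsect{4.2 \ Planar algebras classify the subfactors of one factor}

\noindent{\bf Theorem 4.2.1} There is a II$_1$ factor $\mathbf M$ of cardinality $\cc$ with the following properties.
\begin{itemize}
\item[(i)] Every finite index subfactor of $\mathbf M$ is extremal.
\item[(ii)] Every spherical $C^*$-planar algebra is isomorphic to $P^{N\subset\mathbf M}$ for some finite index subfactor $N\subset\mathbf M$.
\item[(iii)] $P^{N_1\subset\mathbf M}\cong P^{N_2\subset\mathbf M}$ if and only if $\theta(N_1)=N_2$ for some $\theta\in\Aut\mathbf M$.
\item[(iv)] Every countable category has exactly one action on $\mathbf M$ up to conjugacy.
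\end{itemize}

\pf Apply 3.4.1 to the category $\U$ of 2.3. The resulting factor $\mathbf M$ has density at most $\cc$, hence cardinality $\cc$. All its finite index bimodules are balanced, which gives (i). In particular the invertible ones have dimension 1 on each side, so they come from automorphisms. Thus (iv) is a restatement of 2.3.

For (ii), Theorem 4.3.1 of [J3] provides an extremal subfactor with the given planar algebra, hence a pair $(\D,Q)$. Let $\D$ act on $\mathbf M$. The image of $Q$ gives a finite index extension of $\mathbf M$, and by 4.1.2 this is the basic construction for some $N\subset\mathbf M$. By 4.1.1, $N\subset\mathbf M$ has the given planar algebra.

For (iii), suppose the planar algebras are isomorphic, and let $(\D,Q)$ be the pair of $N_1\subset\mathbf M$. By 4.1.1 there are two actions of $\D$ on $\mathbf M$, taking $Q$ to the Q-systems of $N_1$ and $N_2$ respectively. They are conjugate by (iv). At the object $Q$ a conjugacy is an isomorphism $\la\mathbf M,e_{N_1}\ra\to\la\mathbf M,e_{N_2}\ra$ which restricts to an automorphism $\theta$ of $\mathbf M$. By 4.1.2, $\theta(N_1)$ and $N_2$ are unitarily conjugate in $\mathbf M$. The converse is obvious. \qed

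\subsect{4.3 \ The factor cannot be separable}

A planar algebra is called irreducible if its 1-box space is one dimensional.

\stm{Theorem 4.3.1} Let $M$ be a separable II$_1$ factor. Then $\Pi_M$ does not restrict to a bijection from the conjugacy classes of irreducible subfactors of index 16 to the irreducible planar algebras of index 16.

\medskip
We need three lemmas.

\stm{Lemma 4.3.2} An isomorphism between two subfactors as in 4.1.3 carries one intermediate subfactor $L$ onto the other. Modulo inner automorphisms it carries $h$ to $h^{\pm1}$ and $k$ to $k^{\pm1}$.

\pf An automorphism of $M$ fixing $N$ pointwise gives an invertible $M$-$M$ sub-bimodule $T$ of
\[
L^2(M)\otimes_NL^2(M)=\bigoplus_{g\in\la k\ra}L^2(M)\otimes_LL^2(L)_g\otimes_LL^2(M).
\]
If $T$ occurs in the summand of $g$, then as an $L$-$L$ bimodule it contains every element of $\la h\ra g\la h\ra$. It has dimension 4 over $L$, so $g$ normalizes $\la h\ra$, which forces $g=1$. The summand of $1$ consists of the four automorphisms of the dual action. As $N'\cap M=\mathbb C$, these are the only automorphisms fixing $N$. So $L$, their fixed algebra, is determined by $N\subset M$. Then $\la h\ra$ is the image in $\Out L$ of the normalizer of $L$ in $M$, and $\la k\ra$ is the group of automorphisms of $L$ fixing $N$. \qed

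\stm{Lemma 4.3.3} Let $\Gamma'$ be a finitely generated group, $h\in\Gamma'$ an element of order 4, and $\omega'\in H^3(\Gamma',\mathbb T)$ a class trivial on $\la h\ra$. There is a marked group $(\Gamma'',\omega'',h,u)$ with $\Gamma'\subset\Gamma''$ and $\omega''|_{\Gamma'}=\omega'$.

\pf Let $g_1,\dots,g_m\ne1$ generate $\Gamma'$, and form $\Gamma'*\la t\ra$ with $t^2=1$. Choose $4m$ distinct words $c_j$ of the form $h^{e_1}t\cdots h^{e_r}t$, with the same $r$ and all $e_i\in\{1,2,3\}$. Put
\[
x_i=c_{4i-3}\,h\,c_{4i-2}^{-1},\qquad y_i=c_{4i-1}\,g_i\,c_{4i}^{-1}.
\]
For $1\ne g\in\Gamma'$, multiplication by $c_jgc_l^{-1}$ takes any reduced word not beginning with $c_l$ to one beginning with $c_j$. Multiplication by $t$ takes the latter words to words beginning with $t$. By the ping-pong lemma, $t$ and the $x_i,y_i$ generate a free product $\Lambda=\Z_2*\mathbb F_{2m}$.

Now let $u$ have order 4. The group $\la u\ra*\la x_1,\dots,x_m\ra=\Z_4*\mathbb F_m$ has a subgroup of index 2 which is the free product of the cyclic groups generated by $u^2$, the $x_i$ and the $ux_iu^{-1}$. Identify it with $\Lambda$ by $t=u^2$ and $y_i=ux_iu^{-1}$, and put
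\[
\Gamma''=(\Gamma'*\la t\ra)*_\Lambda(\Z_4*\mathbb F_m).
\]
The subgroup $\la h,u\ra$ contains in turn $t$, the $c_j$, the $x_i$, the $y_i$ and the $g_i$, so it is $\Gamma''$. Clearly $u^2$ does not normalize $\la h\ra$. Pull $\omega'$ back to $\Gamma'*\la t\ra$ by the retraction killing $t$. This class vanishes on $\Lambda$, since $H^3(\Lambda,\mathbb T)=H^3(\la t\ra,\mathbb T)$. By the Mayer-Vietoris sequence it extends to a class on $\Gamma''$ that is trivial on $\Z_4*\mathbb F_m$. \qed

\stm{Lemma 4.3.4} Suppose that $M$ is separable, is not McDuff, and that the restriction of $\Pi_M$ in 4.3.1 is a bijection. Let $(\Gamma,\omega,h,k)$ be realized on $L$, with $L\rtimes\la h\ra=M$. Then
\begin{itemize}
\item[(i)] for every finitely generated group $\Delta\rtimes\Gamma$, the natural map $\Gamma\to\GG(L)$ extends to an injective homomorphism $\Delta\rtimes\Gamma\to\GG(L)$;
\item[(ii)] $\Gamma$ is a discrete subgroup of $\GG(L)$.
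\end{itemize}

\pf (i) Let $\Sigma$ be the finite group of automorphisms of $\Gamma$ preserving both $\la h\ra$ and $\la k\ra$. For $\sigma\in\Sigma$ let $\Delta_\sigma$ be $\Delta$ with the action of $\Gamma$ twisted by $\sigma$. The finitely generated group
\[
\Gamma'=\Big(\big(\textstyle\prod_{\sigma}\Delta_\sigma\big)\rtimes\Gamma\Big)*\Z
\]
contains $\Delta\rtimes\Gamma$ and retracts onto $\Gamma$, and each $\sigma$ extends to an automorphism of it. Pull $\omega$ back to $\Gamma'$ and apply 4.3.3. By surjectivity and 4.1.3, the resulting marked group is realized on a factor $\tilde L$ with $\tilde L\rtimes\la h\ra=M$.

By restriction we have a second realization of $(\Gamma,\omega,h,k)$, on $\tilde L$. By injectivity the two corresponding subfactors of $M$ are conjugate. By 4.3.2 the conjugacy transports $\Gamma'\subset\Out\tilde L$ to an embedding $\Gamma'\to\Out L$ whose restriction to $\Gamma$ belongs to $\Sigma$. After composing with an automorphism of $\Gamma'$, this restriction is the identity. The free product $\Gamma'$ has no non-trivial abelian normal subgroup, so by 4.1.4 it injects into $\GG(L)$.

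(ii) Suppose distinct elements $g_n\neq1$ of $\Gamma$ tend to $1$. In $\Gamma*\la t\ra$, with $t$ of infinite order, the commutators $f_n=[g_n,t]$ are a basis of a free subgroup. By counting exponents, $f_1$ is not in the subgroup $K$ generated by all the $f_1^{-1}f_n$. Let $V$ be the $\Z_2$-vector space with basis $(\Gamma*\la t\ra)/K$, and let $v$ be the basis vector $K$. The group $V\rtimes(\Gamma*\la t\ra)$ is finitely generated and retracts onto $\Gamma$, so by (i) we may regard it as a subgroup of $\GG(L)$. There $f_n\to1$, whereas $f_nvf_n^{-1}=f_1vf_1^{-1}\ne v$ for all $n$. This is a contradiction. \qed

\bigskip
{\sc Proof of 4.3.1.} Suppose that we have a bijection.

\medskip
\emph{Case 1: $M$ is McDuff.} We use central sequences, in the spirit of [J2]. Let $\Gamma=\la h\ra*\la k\ra=\Z_4*\Z_4$ act by the Bernoulli shift on $R_1=\bigotimes_\Gamma M_2(\mathbb C)$. Let it act diagonally on $R_2=R_1\otimes\bigotimes_{\mathbb N}M_2(\mathbb C)$, where $h$ and $k$ act by $\operatorname{Ad}\operatorname{diag}(1,-1)$ in each new tensor factor. We obtain realizations of the same marked group on $L_i=M\otimes R_i$, with $L_i\rtimes\la h\ra\cong M\otimes R\cong M$. So the two subfactors are isomorphic, and 4.3.2 applies.

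In $L_2$ there is a central sequence of unitaries $v_n$ with $h(v_n)=k(v_n)=-v_n$. Inner automorphisms act trivially on central sequences in the limit, so $L_1$ has unitaries satisfying these equations asymptotically in $\|\ \|_2$. They are asymptotically orthogonal to the invariant vectors of $L^2(L_1)$. The complement of the invariant vectors is a sum of representations induced from finite subgroups. So the regular representation of $\Gamma$ weakly contains a character, which is impossible as $\Gamma$ is not amenable.

\medskip
\emph{Case 2: $M$ is not McDuff.} Let
\[
\Gamma_0=\la h,k\mid h^4=k^4=1,\ hk^2h^{-1}=kh^2k^{-1}\ra,
\]
and put $x=h^2$, $y=k^2$, $z=hyh^{-1}=kxk^{-1}$. This group is the amalgam of $\la h\ra*\la y\ra$ and $\la x\ra*\la k\ra$ over their common subgroup $\la x\ra*\la y\ra*\la z\ra$ of index 2. For $b=zxyz$ we have $\la x,y,b\ra=\la x,y\ra*\la b\ra$, and $b$ has infinite order. Hence
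\[
b_n:=b^{2^n}\notin K_n:=\la x,y,b_{n+1}\ra .
\]
Apply 4.3.3 to $\Gamma_0\times\mathbb F_2$ with the trivial class, obtaining a marked group $(\Gamma_1,\omega_1,h,u)$. Realize it on $L$ with $L\rtimes\la h\ra=M$. By 4.3.4 we have $\Gamma_1\subset\GG=\GG(L)$.

We claim that every neighbourhood of $1$ in $\GG$ contains an element that commutes with $K_n$ but not with $b_n$. For a subgroup $\Lambda\subset\mathbb F_2$ let $V_\Lambda$ be the $\Z_2$-vector space with basis $\Gamma_1/(K_n\times\Lambda)$, and let $c_\Lambda$ be the trivial coset. By 4.3.4(i) we may regard each $V_\Lambda\rtimes\Gamma_1$ as a subgroup of $\GG$. Then $c_\Lambda$ commutes with $K_n$. The commutator $[c_\Lambda,b_n]$ is the sum of the distinct cosets of $1$ and $b_n$, so its centralizer in $\mathbb F_2$ is $\Lambda$. As there are uncountably many $\Lambda$, the element $b_n$ has uncountably many conjugates under the centralizer of $K_n$. That centralizer is separable, so the stabilizer of $b_n$ is not open in it. This proves the claim.

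Fix a complete metric $d$ on $\GG$. Put $a_0=1$ and $a_{n+1}=a_nc_n$, where $c_n$ is given by the claim and is chosen as follows. By induction $a_n$ commutes with $x$, $y$ and $b_n$, so $[a_{n+1},b_n]=a_n[c_n,b_n]a_n^{-1}\ne1$. If $c_n$ is close enough to $1$, the open condition
\[
0<d([a,b_n],1)<2^{-n}\tag{4.3.5}
\]
holds at $a=a_{n+1}$. We can also arrange that it holds on a closed ball about $a_{n+1}$, of radius less than $2^{-n}$, lying inside the ball chosen at the previous step. The limit $a$ of the $a_n$ then commutes with $x$ and $y$ and satisfies (4.3.5) for all $n$.

Lift $a$ to an automorphism of $L$ and put $k'=aka^{-1}\in\Out L$. Like $k$, it has order 4 and trivial obstruction. In $\GG$ we have $k'^2=y$, which does not normalize $\la h\ra$. So $h$ and $k'$ generate a marked group realized on $L$, and by 4.3.4(ii) it is discrete in $\GG$. But in $\GG$ it contains $x$, $y$, $z=hyh^{-1}$ and $aza^{-1}=k'xk'^{-1}$. It therefore contains $b$ and $aba^{-1}$, hence all the $[a,b_n]$. This contradicts (4.3.5). \qed

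\bigskip\bigskip
\centerline{\bf References}

\begin{verse}
[Bi] D. Bisch, A note on intermediate subfactors, {\it Pacific J. Math.} {\bf 163} (1994), 201--216.

[BH] D. Bisch and U. Haagerup, Composition of subfactors: new examples of infinite depth subfactors, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 29} (1996), 329--383.

[BN] D. Bisch and R. Nicoara, Nonisomorphic hyperfinite subfactors with the same Jones index and $A_\infty$ principal graphs, arXiv:2612.45099.

[BNP] D. Bisch, R. Nicoara and S. Popa, Continuous families of hyperfinite subfactors with the same standard invariant, {\it Internat. J. Math.} {\bf 18} (2007), 255--267.

[BV] A. Brothier and S. Vaes, Families of hyperfinite subfactors with the same standard invariant and prescribed fundamental group, {\it J. Noncommut. Geom.} {\bf 9} (2015), 775--796.

[Co] A. Connes, Outer conjugacy classes of automorphisms of factors, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 8} (1975), 383--419.

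[DM] B. Dushnik and E. W. Miller, Concerning similarity transformations of linearly ordered sets, {\it Bull. Amer. Math. Soc.} {\bf 46} (1940), 322--326.

[DV] S. Deprez and S. Vaes, A classification of all finite index subfactors for a class of group-measure space II$_1$ factors, {\it J. Noncommut. Geom.} {\bf 5} (2011), 523--545.

[FR] S. Falgui\`eres and S. Raum, Tensor $C^*$-categories arising as bimodule categories of II$_1$ factors, {\it Adv. Math.} {\bf 237} (2013), 331--359.

[FV] S. Falgui\`eres and S. Vaes, The representation category of any compact group is the bimodule category of a II$_1$ factor, {\it J. Reine Angew. Math.} {\bf 643} (2010), 171--199.

[Gh] S. K. Ghosh, Planar algebras: a category theoretic point of view, {\it J. Algebra} {\bf 339} (2011), 27--54.

[GJS] A. Guionnet, V. Jones and D. Shlyakhtenko, Random matrices, free probability, planar algebras and subfactors, {\it Clay Math. Proc.} {\bf 11} (2010), 201--239.

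[GY1] L. Giorgetti and W. Yuan, Realization of rigid $C^*$-tensor categories via Tomita bimodules, {\it J. Operator Theory} {\bf 81} (2019), 433--479.

[GY2] L. Giorgetti and W. Yuan, Realization of rigid $C^*$-bicategories as bimodules over type II$_1$ von Neumann algebras, {\it Adv. Math.} {\bf 415} (2023), arXiv:2010.01072.

[Hi] P. Hill, The third axiom of countability for abelian groups, {\it Proc. Amer. Math. Soc.} {\bf 82} (1981), 347--350.

[HNN] G. Higman, B. H. Neumann and H. Neumann, Embedding theorems for groups, {\it J. London Math. Soc.} {\bf 24} (1949), 247--254.

[IPP] A. Ioana, J. Peterson and S. Popa, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups, {\it Acta Math.} {\bf 200} (2008), 85--153.

[J1] V. Jones, Index for subfactors, {\it Invent. Math.} {\bf 72} (1983), 1--25.

[J2] V. Jones, A converse to Ocneanu's theorem, {\it J. Operator Theory} {\bf 10} (1983), 61--63.

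[J3] V. Jones, Planar algebras, I, arXiv:math/9909027.

[JP] C. Jones and D. Penneys, Realizations of algebra objects and discrete subfactors, {\it Adv. Math.} {\bf 350} (2019), 588--661.

[Ke] A. Kechris, {\it Classical Descriptive Set Theory}, Springer (1995).

[Ki] K. Kitamura, Classifiable $C^*$-algebras have quantum symmetries, arXiv:2609.16999.

[LR] R. Longo and J. Roberts, A theory of dimension, {\it K-Theory} {\bf 11} (1997), 103--159.

[LRe] R. Longo and K.-H. Rehren, Nets of subfactors, {\it Rev. Math. Phys.} {\bf 7} (1995), 567--597.

[Ma] T. Masuda, An analogue of Longo's canonical endomorphism for bimodule theory and its application to asymptotic inclusions, {\it Internat. J. Math.} {\bf 8} (1997), 249--265.

[Mu] M. M\"uger, From subfactors to categories and topology I, {\it J. Pure Appl. Algebra} {\bf 180} (2003), 81--157.

[Po1] S. Popa, Classification of amenable subfactors of type II, {\it Acta Math.} {\bf 172} (1994), 163--255.

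[Po2] S. Popa, An axiomatization of the lattice of higher relative commutants of a subfactor, {\it Invent. Math.} {\bf 120} (1995), 427--445.

[Po3] S. Popa, Free-independent sequences in type II$_1$ factors and related problems, {\it Ast\'erisque} {\bf 232} (1995), 187--202.

[Po4] S. Popa, Some properties of the symmetric enveloping algebra of a subfactor, with applications to amenability and property T, {\it Doc. Math.} {\bf 4} (1999), 665--744.

[Po5] S. Popa, On a class of type II$_1$ factors with Betti numbers invariants, {\it Ann. of Math.} {\bf 163} (2006), 809--899.

[Po6] S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I, {\it Invent. Math.} {\bf 165} (2006), 369--408.

[Po7] S. Popa, Constructing MASAs with prescribed properties, {\it Kyoto J. Math.} {\bf 59} (2019), 367--397.

[PP] M. Pimsner and S. Popa, Entropy and index for subfactors, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 19} (1986), 57--106.

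[PS] S. Popa and D. Shlyakhtenko, Universal properties of $L(\mathbb F_\infty)$ in subfactor theory, {\it Acta Math.} {\bf 191} (2003), 225--257.

[Va] S. Vaes, Factors of type II$_1$ without non-trivial finite index subfactors, {\it Trans. Amer. Math. Soc.} {\bf 361} (2009), 2587--2606.

[WW] J. Wan and J. Wu, A half-line of indices of irreducible subfactors of the hyperfinite II$_1$ factor, arXiv:2612.20589.
\end{verse}

\end{document}
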